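\documentclass[reqno,12pt]{amsart}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem*{theo2}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{propo}{Proposition}
\newtheorem{lemme}{Lemma}
\theoremstyle{remark}
\newtheorem*{Remarks}{Remarks}
\newtheorem*{Definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\CY}{\textup{(CY)}}
\newcommand{\Tv}{\textup{(T$_v$)}}

\title{A criterion for the integrality of mirror maps attached to arbitrary periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

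\begin{document}

\begin{abstract}
Let $\tau=c\log z+h(z)$ be any rational function of the periods of a family of smooth projective varieties over a number field. We determine, up to a finite set, the primes at which the Taylor coefficients of $\exp(h)$ are integral. There are only finitely many such primes unless $\tau$ is a canonical coordinate of a variation of Hodge structure of Calabi--Yau type. In that case they are the primes at which Frobenius acts on two explicit vectors as it does on the cohomology of a Tate curve. Nothing is assumed about the local monodromy or the Hodge numbers. At a totally degenerate fibre, we deduce that the only exponentials integral at almost all primes are the monomials in Deligne's canonical coordinates. At a smooth fibre there are none. The proof combines unique factorization in a Picard--Vessiot ring with congruences coming from crystalline cohomology.
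\end{abstract}

\maketitle

\section{Introduction}

\subsection{Mirror maps and periods}\label{sec:periods}

Two solutions $F$ and $F\log z+G$ of a Picard--Fuchs equation define a series $q(z)=z\exp(G/F)$, whose inverse is called a mirror map. In the examples of mirror symmetry $q(z)$ has integer coefficients, although $G$ does not. These examples are very particular: the varieties are Calabi--Yau, the degeneration is maximal, and one integrates the holomorphic volume form over two carefully chosen cycles. We ask how much of this is forced by integrality. We therefore allow any family, any point of the base, and any rational function of the periods.

Fix $\Qb\subset\mathbb{C}$. Let $\cK$ be the field of Puiseux series in $z$ that are algebraic over $\Qb(z)$; it is algebraically closed. Let $Y$ be a smooth projective variety over $\cK$, that is, a family over a curve with a marked point $z=0$. Put $H:=H^n_{\mathrm{dR}}(Y/\cK)$. The horizontal sections of the Gauss--Manin connection on $H$ have their coordinates in $\bigcup_e\Qb((z^{1/e}))[\log z]$. We write $R$ for the $\cK$-algebra generated by these coordinates, and $\cP$ for its field of fractions. Elements of $R$ are called \emph{periods}. We say that $\tau\in\cP$ is \emph{normalized} if
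\[
\tau=c\log z+h,
\]
where $c\in\Qb$ and $h$ is a nonzero Puiseux series with positive exponents.

All our data are defined over a number field $K$, which we take large and Galois over $\Q$. The letter $v$ denotes a finite place of $K$, and $p$ the prime below it. ``Almost all'' means all but finitely many. A series is \emph{$v$-integral} if all its coefficients are. Our aim is to find the places $v$ at which $\exp(h)=z^{-c}e^\tau$ is $v$-integral.

\subsection{Statement of the criterion}\label{sec:statement}

The earlier results are of two kinds. Those of the first kind concern hypergeometric equations. Let $F=\sum_k\frac{(e_1k)!\cdots(e_rk)!}{(f_1k)!\cdots(f_sk)!}z^k$, where the $e_i$ and the $f_j$ form disjoint sequences with the same sum. Lian and Yau \cite{LY}, Zudilin \cite{Zu}, and Krattenthaler and Rivoal \cite{KR} proved that $q(z)\in\mathbb{Z}[[z]]$ for larger and larger families of parameters. The question was then settled in terms of Landau's function $\Delta(x)=\sum\lfloor e_ix\rfloor-\sum\lfloor f_jx\rfloor$ and the largest parameter $M$.

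\begin{theo2}[Delaygue, \cite{Del}]
Suppose that $\Delta\geq0$. If $\Delta\geq1$ on $[1/M,1)$, then $q(z)\in\mathbb{Z}[[z]]$. Otherwise $q(z)$ is $p$-integral for only finitely many $p$.
\end{theo2}

Hypergeometric equations with rational parameters were treated by Roques \cite{Ro}, by Movasati and Shokri \cite{MS}, and by Delaygue, Rivoal and Roques \cite{DRR}. These works use the explicit form of the coefficients.

The results of the second kind deduce integrality from a Frobenius structure. The idea goes back to Dwork \cite{Dw} and Deligne \cite{De3}. It was applied to mirror maps by Kontsevich, Schwarz and Vologodsky \cite{KSV,Vo} and by Beukers and Vlasenko \cite{BV}. For an operator with maximal unipotent monodromy and a suitable integral Frobenius structure, Vargas-Montoya \cite{VM} showed that the $p$-integrality of $q$ is equivalent to a congruence for $F$. M\"oller and Zagier \cite{MZ} found infinitely many primes in the denominators for a Teichm\"uller curve. We know of no earlier necessary condition that applies to an arbitrary family.

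To state our criterion we need three notions. A \emph{constituent} is an irreducible subconnection $E$ of a tensor power of $H$. It carries a Hodge filtration, which is unique once we require that $\Fil^0E=E\neq\Fil^1E$.

If $F\neq0$ is a period, $L_F$ denotes the monic differential operator of least order over $\cK$ that annihilates it. We write $E_F$ for the connection whose horizontal sections are the vectors $(y,y',y'',\dots)$ with $L_Fy=0$. We write $\omega$ for the linear form on $E_F$ given by the first coordinate. The connection $E_F$ is a direct sum of constituents.

Finally, an element of $\cP$ is a quotient of two periods in many ways, and we must choose one.

\begin{Definition}
A period $F$ is a \emph{denominator} of $\tau\in\cP$ if, for some $m\geq1$, it generates the ideal $\{y\in R: y\tau^m\in R\}$.
\end{Definition}

Every normalized $\tau$ has a denominator $F$, and $F$ is a Puiseux series (Lemma~\ref{lem:den}). Our first condition takes the place of the inequality $\Delta\geq1$.
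\begin{itemize}
\item[\CY] \emph{The operator $L_F$ is irreducible and annihilates $\tau F$, we have $\Fil^1E_F=\ker\omega$, and no solution of $L_F$ has a smaller exponent at $z=0$ than $F$.}
\end{itemize}
In other words, $F$ and $\tau F$ are periods of the top Hodge class of a variation whose extreme Hodge number is $1$, and $F$ does not vanish at the limit point.

Assume \CY. Let $s_0$ and $cs_0\log z+s_1$ be the horizontal sections of $E_F$ that correspond to $F$ and $\tau F$. Let $a_0,a_1$ be the values of $s_0,s_1$ in the fibre at $z=0$ of Deligne's canonical extension. For almost all $v$, crystalline Frobenius maps some constituent $E'$, the \emph{antecedent} of $E_F$, to $E_F$. It does so by a semilinear map $\varphi$ that is well defined up to a scalar (Proposition~\ref{prop:ant}). Our second condition involves only the finite-dimensional fibre at $z=0$.
\begin{itemize}
\item[\Tv] \emph{The constituent $E_F$ is its own antecedent at $v$, and there are $\lambda,\mu\in K_v$ such that $\varphi(a_0)=\lambda a_0$ and $\varphi(a_1)=p\lambda a_1+\mu a_0$.}
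\end{itemize}

\begin{theo}\label{th:main}
Let $\tau=c\log z+h$ be a normalized element of $\cP$, and let $F$ be a denominator of $\tau$.
\begin{itemize}
\item[$(i)$] If \CY{} holds then, for almost all $v$, the series $\exp(h)$ is $v$-integral if and only if \Tv{} holds.
\item[$(ii)$] If \CY{} fails, then $\exp(h)$ is $v$-integral for only finitely many $v$.
\end{itemize}
\end{theo}

For most differential equations the denominator is the obvious one.

\begin{cor}\label{cor:op}
Let $\tau$ be normalized, and let $F\neq0$ be a period with $L_F(\tau F)=0$. Suppose that the Galois group of $L_F$ over $\cK$ acts on the solutions by a fundamental representation. This holds if $L_F$ has order $r$ and its group is $\mathrm{SL}_r$, $\mathrm{Sp}_r$, or $\mathrm{SO}_r$ with $r\geq5$. Then $F$ is a denominator of $\tau$, so that Theorem~\ref{th:main} applies to $L_F$ itself.
\end{cor}

The criterion also shows that integrality requires a degeneration.

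\begin{cor}\label{cor:smooth}
Suppose that $Y$ has a smooth projective model at $z=0$. Then, for every normalized $\tau=c\log z+h$, the series $\exp(h)$ is $v$-integral for only finitely many $v$.
\end{cor}

Nothing new is obtained by combining several exponentials.

\begin{cor}\label{cor:several}
Let $\tau_i=c_i\log z+h_i$ be normalized for $1\leq i\leq k$, and let $\xi$ be a power series in $\cP(e^{h_1},\dots,e^{h_k})$. Then $\xi\in\cP(e^{g_1},\dots,e^{g_l})$, where the $g_j$ are $\mathbb{Z}$-linear combinations of the $h_i$, and each $e^{g_j}$ is $v$-integral for almost all the places $v$ at which $\xi$ is.
\end{cor}

We now turn to the degenerations met in mirror symmetry, where the criterion becomes a complete list. We call $H$ \emph{totally degenerate} if two conditions hold. First, its limit mixed Hodge structure at $z=0$ is of Hodge--Tate type. Second, in Steenbrink's spectral sequence for a semistable model, every rational class of $\Gr^W$ is represented by an algebraic cycle on the strata. For $n\leq3$ the second condition follows from the first and the Lefschetz $(1,1)$ theorem, since only $H^0$ and $H^2$ of the strata contribute in even weight.

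In this situation Deligne \cite{De5} attaches canonical coordinates to the extensions of $\Gr^W_{2i+2}$ by $\Gr^W_{2i}$. Their logarithms are of the form $c\log z+\text{constant}+h$. Let $\Lambda$ be the $\Q$-vector space spanned by these series $h$. It is finite-dimensional, and its definition is recalled in Section~\ref{sec:tate}.

\begin{theo}\label{th:tate}
Suppose that $H$ is totally degenerate, and let $h_1,\dots,h_\rho$ be a basis of $\Lambda$. These series are linearly independent over $\Qb$. Let $\tau=c\log z+h$ be a normalized element of $\cP$.
\begin{itemize}
\item[$(i)$] If $h=\sum\beta_jh_j$ with $\beta_j\in\Qb$ then, for almost all $v$, the series $\exp(h)$ is $v$-integral if and only if every $\beta_j$ lies in the subfield $\Q_p$ of $K_v$.
\item[$(ii)$] If $h$ is not of this form, then $\exp(h)$ is $v$-integral for only finitely many $v$.
\end{itemize}
In particular, $\exp(h)$ is integral at almost all places if and only if $h\in\Lambda$.
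\end{theo}

\begin{Remarks}
\begin{itemize}
\item Take the mirror quintic family, with canonical coordinate $q$ and instanton numbers $n_d$. By Theorem~\ref{th:tate}, the series $\exp(h)$ that are integral at almost all places are exactly the series $(q/z)^\alpha\prod_d(1-q^d)^{\beta d^2n_d}$ with $\alpha,\beta\in\Q$.
\item Take a family of curves of genus $g\geq2$ whose monodromy is Zariski dense in $\mathrm{Sp}_{2g}$. Then $\Fil^1H$ has corank $g$. By Corollary~\ref{cor:op}, no normalized quotient of two periods of one differential has an exponential that is integral at infinitely many places.
\item The sufficiency of \CY{} and \Tv{} is proved by the argument of Dwork and Deligne. What is new is their necessity.
\item Unlike \cite{Del}, we obtain no information at a finite set of primes. We do not treat periods of open or singular varieties, nor equations that are not known to come from geometry.
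\end{itemize}
\end{Remarks}

\subsection{Outline of the proof of Theorems \ref{th:main} and \ref{th:tate}}

Section~\ref{sec:frob} constructs the antecedent of a constituent and proves the congruences that we need.

Section~\ref{sec:den} is algebraic. We show that if $F$ is a denominator of $\tau$, then $F'/F$ lies in the differential field generated by $\tau'$. This is how the integrality of $e^\tau$, a nonlinear condition, is passed on to a period.

Section~\ref{sec:suff} proves that the criterion is sufficient.

Section~\ref{sec:nec} proves that it is necessary, and is the core of the paper. At a single large prime, Dwork's congruence for $h$ forces an identity in characteristic $0$ between the periods of the antecedent. Unique factorization then identifies the antecedent with $E_F$.

Theorem~\ref{th:tate} is deduced in Section~\ref{sec:tate}, and the corollaries in Section~\ref{sec:cor}.

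\section{Frobenius congruences}\label{sec:frob}

\subsection{Models}

By semistable reduction \cite{KKMS}, there are a smooth projective curve $X$ over $K$, with $K(z)\subset K(X)\subset\cK$, and a projective semistable family $f:\mathcal{Y}\to X$ with geometric generic fibre $Y$. We may enlarge $K$ and $X$ so that any finite amount of data over $\cK$ is defined over $K(X)$. We also arrange that the Zariski closure of the monodromy group is connected.

The inclusion $K(X)\subset\cK$ singles out a point $0\in X(K)$. Its completed local ring is $K[[t]]$, where $t=z^{1/e}$. From now on $\theta=t\,d/dt$, the connection $\nabla$ is taken along $\theta$, and we write $\tau=c\log t+h$. This only multiplies $c$ by $e$.

Let $\bH=\bigoplus_{k\leq k_0}H^{\otimes k}$, where $k_0$ is large enough for $\bH$ to contain the finitely many constituents under consideration. By Deligne's semisimplicity theorem \cite[4.2.6]{De1},
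\begin{equation}\label{eq:dec}
\bH=\bigoplus_EE\otimes M_E,
\end{equation}
where the $E$ are pairwise non-isomorphic constituents and the $M_E$ are $K$-vector spaces.

By \cite[Proposition 1.13]{De4}, each $E$ underlies a polarizable complex variation of Hodge structure, unique up to renumbering. Moreover the $M_E$ carry Hodge structures for which \eqref{eq:dec} respects the filtrations. These filtrations are defined over $K$. Indeed, if $b$ is the lowest jump of $M_E$, then $\Fil^iE=\{x:x\otimes M_E\subset\Fil^{i+b}\bH\}$ and $\Fil^jM_E=\{w:E\otimes w\subset\Fil^j\bH\}$.

The bundle $R^nf_*\Omega^\bullet_{\mathcal{Y}/X}(\log)$ is the extension of $H$ to $X$ with nilpotent residues, and its Hodge filtration consists of subbundles \cite{St}. Hence the filtered decomposition \eqref{eq:dec} extends to $X$. We write $\cE$ for the completion at $0$ of the extension of $E$. It is a free $K[[t]]$-module. We put $\cE_0=\cE/t\cE$, and we let $-N$ be the nilpotent endomorphism of $\cE_0$ induced by $\nabla$. The image of $x\in\cE$ in $\cE/\Fil^1$ is denoted by $\overline{x}$. The notations $\cH$ and $\cH_0$ have the same meaning for $H$.

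We fix algebraic bases of the bundles near $0$, and bases of the $M_E$, all adapted to the filtrations. We discard the finitely many places that are ramified or at which these data have bad reduction. For the others, let $\cO$ be the ring of integers of $K_v$ and $\sigma$ its Frobenius automorphism. For $g=\sum g_kt^k$, put $g^\varphi=\sum\sigma(g_k)t^{pk}$.

A vector is \emph{integral} if its coordinates lie in $\cO[[t]]$. A statement made ``modulo $t^B$'' concerns only the coefficients of index less than $B$. By Eisenstein's theorem, a given element of $\cK$ has integral coefficients at almost all places. We use this without further comment.

\subsection{The antecedent of a constituent}

We use the following logarithmic and relative form of Mazur's theorem.

\begin{theo2}[Faltings, {\cite[Theorem 6.2]{Fa}}]
For almost all $v$, the $v$-adic completion of $R^nf_*\Omega^\bullet_{\mathcal{Y}/X}(\log)$ is a logarithmic $F$-crystal on the reduction of $X$, and it is strongly divisible with respect to the Hodge filtration.
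\end{theo2}

Evaluate this crystal on $\cO[[t]]$, with the lifting $g\mapsto g^\varphi$ of Frobenius. We obtain a semilinear map $\varphi$ such that, in coordinates,
\begin{equation}\label{eq:FL}
\nabla\varphi=p\varphi\nabla,\qquad\varphi(x)=U\cdot\mathrm{diag}(p^{d_1},\dots,p^{d_r})\cdot x^\varphi,\qquad U\in\mathrm{GL}_r(\cO[[t]]).
\end{equation}
Here $d_i$ is the Hodge level of the $i$-th basis vector of the source. These properties pass to tensor products and direct sums, hence to $\bH$. Enlarging $X$ replaces the $F$-isocrystal by its pull-back, and does not change $\varphi$ on $\cH_0\otimes K_v$.

It is well known that Frobenius permutes the summands of a Gauss--Manin connection; compare \cite{KS}. We need the following precise form.

\begin{propo}\label{prop:ant}
For almost all $v$, there is a permutation $E\mapsto E'$ of the constituents in \eqref{eq:dec} with the following properties. The constituents $E$ and $E'$ have the same rank. The restriction of $\varphi$ to $\cE'\otimes M_{E'}$ is a tensor product $\varphi_E\otimes\psi_E$ of semilinear maps $\cE'\to\cE$ and $M_{E'}\to M_E$, defined over $K_v$. The map $\varphi_E$ satisfies \eqref{eq:FL}.
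\end{propo}

\begin{proof}
Since $X$ is proper, the endomorphism algebra of the isocrystal $\bH$ is the algebra of horizontal algebraic endomorphisms, namely $A=\prod_E\mathrm{End}(M_E)\otimes K_v$. Pull-back by Frobenius gives a $\sigma$-semilinear ring endomorphism $\alpha$ of $A$ such that $\varphi\circ a=\alpha(a)\circ\varphi$. It is injective because $\varphi$ is, so it is bijective.

Thus $\alpha$ permutes the simple factors of $A$. Let $E'$ index the factor that is sent to the factor of $E$. By the Skolem--Noether theorem, $\alpha$ is given on it by conjugation by a semilinear bijection $\psi_E$. The relation $\varphi\circ a=\alpha(a)\circ\varphi$ then gives $\varphi=\varphi_E\otimes\psi_E$.

Write the matrices of $\varphi_E$ and $\psi_E$ in the form \eqref{eq:FL}, with matrices $U_1$ and $U_2$ in place of $U$. Then $U_2$ is constant and square, and $U_1\otimes U_2$ is invertible over $\cO[[t]]$. In particular $U_1$ is square. Rescale the two factors so that $U_2$ is integral and nonzero modulo $p$. Then $U_1$ is integral, and taking determinants shows that it is invertible.
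\end{proof}

We call $E'$ the \emph{antecedent} of $E$ at $v$, and we write $\varphi$ for $\varphi_E$. For a direct sum of constituents, we define the antecedent and $\varphi$ summand by summand. Objects attached to $E'$ carry a prime.

\subsection{Preparatory lemmas}

The first lemma is that of Dieudonn\'e and Dwork, over the unramified ring $\cO$; see \cite{De3}.

\begin{lemme}\label{lem:DD}
Let $h\in tK_v[[t]]$. Then $\exp(h)\in\cO[[t]]$ if and only if $h^\varphi-ph\in p\cO[[t]]$.
\end{lemme}

\begin{lemme}\label{lem:S}
Let $E$ be a direct sum of constituents. There is a unique $K$-linear map $S:\cE_0\to\cE$ such that $(Sa)(0)=a$ and $\nabla S=-SN$. The horizontal sections of $E$ are the $St^Na$. For almost all $v$:
\begin{itemize}
\item[$(i)$] $S$ is integral modulo $t^p$;
\item[$(ii)$] $\varphi(S'a)=S\varphi(a)$ for all $a\in\cE'_0\otimes K_v$;
\item[$(iii)$] $S$ converges in the open $v$-adic unit disc.
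\end{itemize}
\end{lemme}

\begin{proof}
Write $\nabla=\theta-N+\sum_{j\geq1}C_jt^j$ and $S=\sum S_kt^k$. The conditions on $S$ read $S_0=1$ and $(k-\mathrm{ad}\,N)S_k=-\sum_{j\geq1}C_jS_{k-j}$. Since $\mathrm{ad}\,N$ is nilpotent, this gives existence, uniqueness and $(i)$.

The operator $\nabla$ is bijective on $t\cE$. So the image of $S$ is the set of vectors killed by a power of $\nabla$. As $\nabla\varphi=p\varphi\nabla$, we obtain $(ii)$.

It suffices to prove $(iii)$ for $\bH$. If $\Phi$ is the matrix of $\varphi$, then $(ii)$ reads $S=\Phi S^\varphi\Phi(0)^{-1}$. Choose $d$ such that $p^d\Phi(0)^{-1}$ is integral. By induction on $k$, the matrix $p^{dk}S$ is integral modulo $t^{p^k}$, whence $(iii)$.
\end{proof}

A linear form $\omega$ on $E$ is \emph{cyclic} if $\omega,\nabla\omega,\nabla^2\omega,\dots$ span the dual of $E$. The next lemma recovers congruences for a vector from congruences for its image under $\omega$. Its second part rests on the relation between Frobenius and the Hodge filtration modulo $p$, which Katz exploited in \cite{Ka}.

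\begin{lemme}\label{lem:cyc}
Let $E$ be a direct sum of constituents, and let $\omega$ be a cyclic form whose coordinates lie in $\cK\cap K[[t]]$. The following statements hold for almost all $v$, for vectors with coordinates in $K_v[[t]]$.
\begin{itemize}
\item[$(i)$] Let $x$ be a vector of $\cE$. If $\omega(x)$ and $\nabla x$ are integral, then so is $x$.
\item[$(ii)$] Let $x$ be a vector of $\cE'$ that is integral modulo $t^B$. If $\omega(\varphi x)\equiv0\bmod(p,t^{Bp})$, then $\overline{x}\equiv0\bmod(p,t^B)$.
\end{itemize}
\end{lemme}

\begin{proof}
Let $r$ be the rank of $E$, and let $D$ be the matrix with rows $\omega,\nabla\omega,\dots,\nabla^{r-1}\omega$. There is an integer $d$ such that, for almost all $v$, the matrix $D$ is integral and $\det D\in t^d\cO[[t]]^\times$. We assume that $p>d$. We shall use the formula
\[
(\nabla^{j+1}\omega)(x)=\theta\big((\nabla^j\omega)(x)\big)-(\nabla^j\omega)(\nabla x).
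\]
In case $(i)$, it shows that $Dx$ is integral. Hence $t^dx$ is integral, and so is $x$.

In case $(ii)$, we may truncate $x$ and assume that it is integral. Then $\nabla\varphi x\equiv0\bmod p$, so the formula gives $D\varphi x\equiv0\bmod(p,t^{Bp})$. Therefore the reduction of $\varphi x$ modulo $p$ has order at least $Bp-d$ in $t$. By \eqref{eq:FL}, this order is $p$ times the order of the reduction of $\overline{x}$. The latter is thus at least $B$.
\end{proof}

\section{Denominators}\label{sec:den}

We refer to \cite[Chapters 1, 2 and 5]{PS} for differential Galois theory. The ring $R$ is the Picard--Vessiot ring of $H$ over $\cK$. Its Galois group $\bG$ becomes over $\mathbb{C}$ the Zariski closure of the monodromy group. It is therefore connected and semisimple \cite[4.2.9]{De1}. We note two consequences.

First, $\log t\notin\cP$, since otherwise $g\mapsto g(\log t)-\log t$ would be a nonzero additive character of $\bG$. Second, every irreducible representation of $\bG$ occurs in a tensor power of a faithful one. So every finite-dimensional $\bG$-stable $\Qb$-subspace of $R$ is the solution space of an operator whose connection is a direct sum of constituents.

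Since $\cK$ is algebraically closed, the torsor $\mathrm{Spec}\,R$ is trivial. Thus $R\simeq\cK\otimes\Qb[\bG]$, with $\bG$ acting by translation. Let $\widetilde{\bG}$ be the simply connected cover of $\bG$, let $Z$ be the kernel of $\widetilde{\bG}\to\bG$, and put
\[
\widetilde{R}=\cK\otimes\Qb[\widetilde{\bG}].
\]
This ring is factorial \cite{Po1}, its group of units is $\cK^\times$, it is flat over $R$, and $R=\widetilde{R}^Z$.

\begin{lemme}\label{lem:den}
A normalized element $\tau$ has a denominator. Let $F$ be any denominator, and let $m$ be the integer in its definition.
\begin{itemize}
\item[$(i)$] $F$ is a Puiseux series, and $\tau^jF\in R$ for $0\leq j\leq m$.
\item[$(ii)$] $\theta F/F$ belongs to $\cK(\theta h,\theta^2h,\dots)$.
\end{itemize}
\end{lemme}

\begin{proof}
Write $\tau=y_1/y_0$ with $y_0,y_1$ coprime in $\widetilde{R}$. Let $g\in\widetilde{\bG}(\Qb)$ satisfy $g\tau\in\tau+\Qb$. Then $y_0$ and $gy_0$ are both denominators of $g\tau$ in lowest terms, so $gy_0=uy_0$ with $u\in\cK^\times$. Since $u$ is an eigenvalue of $g$, it lies in $\Qb$.

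This applies to $g\in Z$. Hence $y_0^m\in R$ for $m=\#Z$, and $y_0^m$ is then a denominator. Conversely, let $F$ be a denominator for the integer $m$. By flatness it generates the ideal $\{y\in\widetilde{R}:y\tau^m\in\widetilde{R}\}$, so $F\in\cK^\times y_0^m$. Thus $\tau^jF$ lies in $\widetilde{R}\cap\cP=R$ for $j\leq m$.

We have also shown that every $g\in\bG(\Qb)$ with $g\tau\in\tau+\Qb$ multiplies $F$ by a constant. The automorphism $\log t\mapsto\log t+1$ is such an element, and it is unipotent. So it fixes $F$, which proves $(i)$. Every $g$ that fixes $\theta\tau=c+\theta h$ is also such an element, and so it fixes $\theta F/F$. The Galois correspondence gives $(ii)$.
\end{proof}

We shall also need a degree function. Choose a total order on the weights of $\widetilde{\bG}$, compatible with addition, for which the positive roots are positive. Let $V_\nu$ be the irreducible representation with highest weight $\nu$, and let $\widetilde{R}_\nu$ be the corresponding isotypic component of $\widetilde{R}$. For $y\neq0$, let $\deg y$ be the largest $\nu$ such that $y$ has a nonzero component in $\widetilde{R}_\nu$. Then $\deg y=0$ only for $y\in\cK^\times$, and
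\begin{equation}\label{eq:deg}
\deg(yy')=\deg y+\deg y'.
\end{equation}
Indeed, $\widetilde{R}_\nu\widetilde{R}_{\nu'}$ has no component of weight larger than $\nu+\nu'$. Its component of weight $\nu+\nu'$ is given by multiplying sections of two line bundles on the square of the flag variety, and this variety is irreducible (see \cite{Po2}).

\begin{lemme}\label{lem:deg}
Let $F,F'\in R$ be nonzero, with $F$ dividing $F'$. Suppose that $F'$ lies in an irreducible $\bG$-stable $\Qb$-subspace of $R$ of dimension at most $\dim V_{\deg F}$. Then $F'/F\in\cK^\times$.
\end{lemme}

\begin{proof}
By \eqref{eq:deg}, the highest weight of this subspace is $\deg F+\nu$, where $\nu=\deg(F'/F)$ is dominant. If $\nu\neq0$, Weyl's dimension formula gives $\dim V_{\deg F+\nu}>\dim V_{\deg F}$. Hence $\nu=0$.
\end{proof}

\section{Proof of the sufficiency in Theorem \ref{th:main}}\label{sec:suff}

The following statement is a version of the argument of \cite{Dw,De3,KSV}. It needs no ordinarity assumption.

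\begin{propo}\label{prop:suff}
Let $\mathcal{M}$ be a free $\cO[[t]]$-module of finite rank, $\omega$ a surjective linear form on $\mathcal{M}$, and $\varphi$ a semilinear endomorphism with $\varphi(\ker\omega)\subset p\mathcal{M}$. Let $s_0,s_1$ be vectors with coordinates in $K_v[[t]]$, and let $h\in tK_v[[t]]$. Assume that $s_0(0)$ and $s_1(0)$ are integral, that $\omega(s_0)(0)\in\cO^\times$, and that
\[
\omega(s_1)=h\,\omega(s_0),\qquad\varphi s_0=\lambda s_0,\qquad\varphi s_1=p\lambda s_1+\mu s_0
\]
for some $\lambda\in\cO^\times$ and $\mu\in K_v$. Then $\exp(h)\in\cO[[t]]$.
\end{propo}

\begin{proof}
If $s_0$ is integral modulo $t^k$, then $s_0=\lambda^{-1}\varphi s_0$ is integral modulo $t^{pk}$. So $s_0$ is integral, and $\mathcal{M}=\cO[[t]]s_0\oplus\ker\omega$. Let $\pi$ be the projection onto the second summand. The vector $x=s_1-hs_0$ is killed by $\omega$, and
\begin{equation}\label{eq:suff}
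\frac{\varphi x}{p\lambda}=x+\Big(h-\frac{h^\varphi}{p}+\frac{\mu}{p\lambda}\Big)s_0.
\end{equation}
Thus $x=\pi(\varphi x/p\lambda)$. Now $\varphi/p$ is integral on $\ker\omega$, and $x(0)$ is integral. The same induction therefore shows that $x$ is integral. Hence the coefficient of $s_0$ in \eqref{eq:suff} is integral. Removing its constant term gives $h-h^\varphi/p\in\cO[[t]]$, and Lemma~\ref{lem:DD} applies.
\end{proof}

Suppose that \CY{} holds, and put $E=E_F$. Multiplying $F$ by a power of $t$ multiplies $\omega$ by the same power and does not affect our conditions. So we may assume that $\omega:\cE\to K[[t]]$ is surjective. The smallest exponent of a solution $\omega(St^Na)$ is then $0$. Since $F=\omega(Sa_0)$, the last clause of \CY{} is equivalent to
\begin{equation}\label{eq:extremal}
a_0\notin\Fil^1\cE_0.
\end{equation}
For almost all $v$, the vectors $a_0,a_1$ are integral and \eqref{eq:extremal} persists modulo $p$. By \eqref{eq:FL}, the vector $\varphi(a_0)$ is then integral and nonzero modulo $p$. If \Tv{} holds, it follows that $\lambda$ is a unit. By Lemma~\ref{lem:S}$(ii)$, the relations in \Tv{} also hold for $s_0=Sa_0$ and $s_1=Sa_1$. Proposition~\ref{prop:suff} shows that $\exp(h)$ is $v$-integral.

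\section{Proof of the necessity in Theorem \ref{th:main}}\label{sec:nec}

The rest of Theorem~\ref{th:main} is contained in the following statement.

\begin{propo}\label{prop:nec}
Let $F$ be a denominator of a normalized element $\tau$. There is a finite set $\Sigma$ of places with the following property. If $\exp(h)$ is $v$-integral for some $v\notin\Sigma$, then \CY{} and \Tv{} hold.
\end{propo}

In this section $v$ is a place at which $\exp(h)$ is integral. We enlarge $\Sigma$ finitely many times as we go.

Let $m$ be the integer attached to $F$. Let $V\subset R$ be the $\Qb$-span of the $\bG$-orbits of the periods $\tau^jF/j!$, for $0\leq j\leq m$. It is the solution space of an operator. Its connection is a direct sum of constituents $E=\bigoplus E_i$, and the first coordinate $\omega$ is a cyclic form on $E$. After multiplying $F$ by a power of $t$, we may assume that $\omega$ has its coordinates in $K[[t]]$.

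Let $St^Na_j$ be the horizontal section corresponding to $\tau^jF/j!$, and put $a_{-1}=0$. Differentiate with respect to $\log t$, and also set $\log t=0$. This gives
\begin{equation}\label{eq:aj}
Na_j=ca_{j-1},\qquad\omega(Sa_j)=\frac{h^jF}{j!}.
\end{equation}
By the definition of $\deg F$, we can number the summands so that the horizontal sections of $E_1$ form the representation $V_{\deg F}$, and $a_0$ has a nonzero component in $E_1$.

\subsection{The denominator is integral}\label{sec:Fint}

The series $\theta h$ is the logarithmic derivative of a unit of $\cO[[t]]$, so it is integral. By Lemma~\ref{lem:den}$(ii)$ we have $\theta F/F=P/Q$, where $P$ and $Q\neq0$ are fixed polynomial expressions in $\theta h,\theta^2h,\dots$ with coefficients in $\cK$. For $v\notin\Sigma$, these two series are integral and the leading coefficient of $Q$ is a unit. Hence $\theta F/F$ is integral.

By Lemma~\ref{lem:S}$(iii)$, the series $F$ converges in the open unit disc. It has no zero there other than $0$, since such a zero would be a pole of $\theta F/F$. Its leading coefficient is a unit for $v\notin\Sigma$. Its Newton polygon then shows that $F\in\cO[[t]]$.

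\subsection{From congruences to identities}\label{sec:lift}

The passage from a congruence at a large prime to an identity is familiar in the hypergeometric case \cite{Del,Ro}. Here it is possible because the antecedent $E'=\bigoplus E_i'$ and the number $c'=\sigma^{-1}(c)$ range over a finite set as $v$ varies.

For each possible pair $(E',c')$, consider two homogeneous linear systems over $K$. The first has one unknown $b\in\cE'_0$:
\begin{equation}\label{eq:sysA}
N'b=0,\qquad\overline{S'b}=0.
\end{equation}
The second has unknowns $b_0,\dots,b_m\in\cE'_0$, with $b_{-1}=0$:
\begin{equation}\label{eq:sysB}
N'b_j=c'b_{j-1},\qquad\overline{S'b_j}=\frac{h^j}{j!}\,\overline{S'b_0}\qquad(0\leq j\leq m).
\end{equation}
We shall use the following fact several times.
\begin{itemize}
\item[$(*)$] On a constituent, a nonzero linear form defined over $\cK$ kills no nonzero horizontal section.
\end{itemize}
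Indeed, the forms that kill a given horizontal section make up a subconnection of the dual. Since $\Fil^1E_i'\neq E_i'$, it follows from $(*)$ that \eqref{eq:sysA} has only the zero solution.

The systems have finitely many unknowns. So there is an integer $B$, independent of $v$, such that each system is equivalent to its truncation modulo $t^B$. We enlarge $\Sigma$ so that $p>\max(B,m)$, and so that each truncated system has integral coefficients and keeps its rank modulo $v$. Then \emph{every solution modulo $(p,t^B)$ is the reduction of an exact solution over $K$}.

\begin{lemme}\label{lem:key}
System \eqref{eq:sysB} has a solution over $K$ such that the component of $b_0$ in $E_1'$ does not lie in $\Fil^1$.
\end{lemme}

\begin{proof}
The map $\varphi:\cE'_0\otimes K_v\to\cE_0\otimes K_v$ is bijective. Define $a_j'$ by $\varphi(a_j')=p^ja_j$. Since $N\varphi=p\varphi N'$, equation \eqref{eq:aj} and Lemma~\ref{lem:S}$(ii)$ give
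\begin{equation}\label{eq:ajprime}
N'a_j'=c'a'_{j-1},\qquad\omega\big(\varphi(S'a_j')\big)=\frac{(ph)^jF}{j!}.
\end{equation}
As $\theta h$ is integral, $ph$ is integral modulo $t^{p^2}$. By Section~\ref{sec:Fint}, the last series in \eqref{eq:ajprime} is therefore integral modulo $t^{Bp}$.

We show by induction on $j$ that $a_j'$ is integral. If it is not, there is a $k\geq1$ such that $b=p^ka_j'$ is integral and nonzero modulo $p$. By \eqref{eq:ajprime}, we have $N'b\equiv0\bmod p$ and $\omega(\varphi(S'b))\equiv0\bmod(p,t^{Bp})$. Lemmas~\ref{lem:S}$(i)$ and~\ref{lem:cyc}$(ii)$ give $\overline{S'b}\equiv0\bmod(p,t^B)$. So $b$ is a nonzero solution of \eqref{eq:sysA} modulo $(p,t^B)$, which is impossible.

The vector $x_j=S'a_j'-(h^j/j!)S'a_0'$ is now integral modulo $t^B$. By \eqref{eq:ajprime} and Lemma~\ref{lem:DD},
\[
\omega(\varphi x_j)=\frac{(ph)^j-(h^\varphi)^j}{j!}\,F\equiv0\mod(p,t^{Bp}).
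\]
Lemma~\ref{lem:cyc}$(ii)$ gives $\overline{x_j}\equiv0\bmod(p,t^B)$. Thus $(a_j')$ solves \eqref{eq:sysB} modulo $(p,t^B)$, and it is congruent modulo $p$ to an exact solution $(b_j)$.

For $v\notin\Sigma$, the component of $a_0=\varphi(a_0')$ in $E_1$ is nonzero modulo $p$. Since $\varphi$ is divisible by $p$ on $\Fil^1$, the component of $a_0'$ in $E_1'$ does not lie in $\Fil^1$ modulo $p$. The same is then true of $b_0$.
\end{proof}

\subsection{Verification of \CY}

Project the solution given by Lemma~\ref{lem:key} to $E_1'$, and keep the notation $(b_j)$. Let $\omega'$ be any nonzero linear form on $E_1'$, defined over $\cK$, that vanishes on $\Fil^1$. Put $F'=\omega'(S'b_0)$. By $(*)$, it is a nonzero period. By \eqref{eq:sysB} and the binomial formula,
\begin{equation}\label{eq:powers}
\frac{(c'\log t+h)^j}{j!}\,F'=\omega'\big(S't^{N'}b_j\big)\in R\qquad(0\leq j\leq m).
\end{equation}
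Taking $j=1$, we see that $c'\log t+h\in\cP$. As $\tau\in\cP$ and $\log t\notin\cP$, we conclude that
\begin{equation}\label{eq:c}
c'=c,\qquad\text{that is,}\qquad\sigma(c)=c.
\end{equation}
Taking $j=m$, we obtain $\tau^mF'\in R$. Since $F$ is a denominator, it divides $F'$.

The period $F'$ lies in the image under $\omega'$ of the horizontal sections of $E_1'$. This is an irreducible representation. By Proposition~\ref{prop:ant}, its dimension is the rank of $E_1$, which is $\dim V_{\deg F}$. Lemma~\ref{lem:deg} gives $F'\in\cK^\times F$.

So every form $\omega'$ as above can be rescaled to satisfy $\omega'(S'b_0)=F$. By $(*)$, this equation has at most one solution $\omega'$. Hence $\Fil^1E_1'$ has corank $1$, and it equals $\ker\omega'$.

The same equation identifies $(E_F,\omega)$ with $(E_1',\omega')$. Thus $L_F$ is irreducible and $\Fil^1E_F=\ker\omega$. By \eqref{eq:powers} and \eqref{eq:c}, $L_F$ annihilates $\tau F$. Since $b_0\notin\Fil^1$, condition \eqref{eq:extremal} holds. This proves \CY.

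Finally, the solution space of $L_F$ is irreducible and contains $F$, so it is $V_{\deg F}$. Therefore $E_1\simeq E_F\simeq E_1'$, which means that $E_F$ is its own antecedent.

\subsection{Verification of \Tv}

We return to the notation of Section~\ref{sec:suff}. Thus $E=E_F$, the form $\omega$ is surjective, $\omega(s_0)=F$ and $\omega(s_1)=hF$.

Let $\mathcal{L}$ be the $\cO$-module of integral vectors $x$ of $\cE$ such that $\nabla x=0$. It is stable under $\varphi$, and evaluation at $0$ embeds it in the lattice of integral vectors of $\cE_0\otimes K_v$. By Section~\ref{sec:Fint} and Lemma~\ref{lem:cyc}$(i)$, it contains $s_0$.

We claim that $\mathcal{L}$ has rank $1$. Let $x\in\mathcal{L}$ satisfy $\varphi x\in p\mathcal{L}$. By \eqref{eq:FL} we have $\overline{x}\equiv0\bmod p$, that is, $\omega(x)\equiv0\bmod p$. Lemma~\ref{lem:cyc}$(i)$ gives $x/p\in\mathcal{L}$. So $\varphi$ is injective on the finite group $\mathcal{L}/p\mathcal{L}$, and hence $\varphi(\mathcal{L})=\mathcal{L}$. On the other hand, $\Fil^1$ has corank $1$, so $\bigwedge^2\varphi$ is divisible by $p$. It follows that $\bigwedge^2\mathcal{L}$ is divisible by every power of $p$ in the second exterior power of the integral lattice. It is therefore zero, as claimed.

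Consequently $\varphi s_0=\lambda s_0$ with $\lambda\in\cO^\times$. The vector $x=s_1-hs_0$ satisfies $\omega(x)=0$ and $\nabla x=-(c+\theta h)s_0$. By Lemma~\ref{lem:cyc}$(i)$ it is integral. By Lemma~\ref{lem:DD}, so is
\[
y:=\varphi s_1-p\lambda s_1=\varphi x-p\lambda x+\lambda(h^\varphi-ph)s_0.
\]
Since $\nabla s_1=-cs_0$, we have $\nabla y=p\lambda(c-\sigma(c))s_0$, and this vanishes by \eqref{eq:c}. Thus $y\in\mathcal{L}$, and $y=\mu s_0$ for some $\mu$. Evaluating at $0$ gives \Tv. This completes the proof of Proposition~\ref{prop:nec} and of Theorem~\ref{th:main}.

\section{Proof of Theorem \ref{th:tate}}\label{sec:tate}

\subsection{Canonical coordinates}

Assume that $H$ is totally degenerate. The weight filtration $W$ on $\cH_0$ is the monodromy filtration of $N$, so it is stable under $\varphi$. Cycle classes give each $\Gr^W_{2i}$ a $\Q$-structure. For almost all $v$, Steenbrink's spectral sequence becomes over $K_v$ the weight spectral sequence of log-crystalline cohomology, which is compatible with Frobenius \cite{Mo,Na}. Hence
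\begin{equation}\label{eq:gr}
\varphi\text{ acts on the rational classes of }\Gr^W_{2i}\text{ as multiplication by }p^i.
\end{equation}

The Hodge--Tate condition means that $\cH_0=\bigoplus I^i$, where $I^i=\Fil^i\cap W_{2i}\simeq\Gr^W_{2i}$. Use $S$ to identify $\cH$ with $\cH_0\otimes K[[t]]$. The filtration $S^{-1}(\Fil\,\cH)$ is still opposite to $W$. So there is a unique automorphism $u$ of $\cH_0\otimes K[[t]]$ that preserves $W$, acts trivially on $\Gr^W$, and satisfies
\[
Su\big(\Fil^i\cH_0\otimes K[[t]]\big)=\Fil^i\cH\qquad\text{for all }i.
\]
Write $u=1+u_1+u_2+\cdots$, where $u_j$ maps $I^i$ to $I^{i-j}\otimes tK[[t]]$. Up to constant factors, Deligne's canonical coordinates are the exponentials of the entries of $N\log t-u_1$, in rational bases of the $\Gr^W_{2i}$. By definition, \emph{$\Lambda$ is the $\Q$-span of the entries of $u_1$} in such bases.

By uniqueness, $u$ is compatible with tensor powers, exterior powers and filtered direct summands. In each of these, the entries of $u_1$ lie in $\Qb\Lambda$. Consider such a connection whose lowest piece $I^b$ is a line, spanned by $a_0$. Let $\omega$ be a linear form with kernel $\Fil^{b+1}$, and let $a_1\in I^{b+1}$. Then $S(a_1+u_1a_1)=Sua_1$ is killed by $\omega$. Therefore
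\begin{equation}\label{eq:u1}
u_1a_1=-\frac{\omega(Sa_1)}{\omega(Sa_0)}\,a_0.
\end{equation}

\begin{lemme}\label{lem:Lambda}
$(i)$ If $h\in\Lambda$, then $\exp(h)$ is $v$-integral for almost all $v$.

$(ii)$ If $c\log t+h$ is a normalized element of $\cP$ and $\exp(h)$ is $v$-integral for infinitely many $v$, then $h\in\Qb\Lambda$.
\end{lemme}

\begin{proof}
$(i)$ By Lemma~\ref{lem:DD}, we may assume that $-h$ is an entry of the block $I^{i+1}\to I^i$ of $u_1$. We work in $\bigwedge^dH$, where $d=\dim W_{2i}$. Its lowest piece $I^b$ is spanned by the exterior product $a_0$ of the rational basis vectors of the $I^j$ with $j\leq i$. In $a_0$, replace the basis vector of $I^i$ indexing our entry by the basis vector of $I^{i+1}$ indexing it. We obtain $a_1\in I^{b+1}$ with $u_1a_1=-ha_0$. By \eqref{eq:u1}, $\omega(Sa_1)=h\,\omega(Sa_0)$.

By \eqref{eq:FL}, the map $p^{-b}\varphi$ is integral, and it is divisible by $p$ on $\ker\omega$. By \eqref{eq:gr}, it fixes $a_0$ and sends $a_1$ into $pa_1+K_va_0$. Lemma~\ref{lem:S}$(ii)$ and Proposition~\ref{prop:suff} give the result.

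$(ii)$ Let $F$ be a denominator and $E=E_F$. By Theorem~\ref{th:main}, \CY{} holds, and \Tv{} holds for infinitely many $v$. Choose $k$ such that $E$ occurs in $H^{\otimes k}$, with isotypic component $E\otimes M$. The graded pieces of its monodromy filtration are of the form $\Gr^W(\cE_0)\otimes M$, and each has only one Hodge jump. So $M$ has only one jump. Hence $E$, with its filtration shifted by some integer $b$, is a filtered direct summand of $H^{\otimes k}$. By \CY, its lowest piece $I^b$ is a line.

Take a large $v$ satisfying \Tv, and let $\delta$ be its residue degree. The linear map $\varphi_E^\delta\otimes\psi_E^\delta$ acts on $\Gr^W_{2i}$ as $p^{\delta i}$. So $\varphi_E^\delta$ acts on $\Gr^W_{2b+2j}\cE_0$ as $\kappa p^{\delta j}$, for some $\kappa\in K_v^\times$. These eigenvalues are integral. We saw in Section~\ref{sec:suff} that $\lambda$ is a unit, so the eigenvalue of $\varphi_E^\delta$ on $a_0$ must be $\kappa$. By \Tv, its eigenvalues on the plane spanned by $a_0$ and $a_1$ are $\kappa$ and $\kappa p^\delta$.

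Thus $a_0\in I^b$ and $a_1\in W_{2b+2}$. Since $h(0)=0$, we also have $a_1\in\Fil^{b+1}$, so $a_1\in I^{b+1}$. Now \eqref{eq:u1} gives $u_1a_1=-ha_0$, and so $h\in\Qb\Lambda$.
\end{proof}

\subsection{End of the proof}

Part $(ii)$ of Theorem~\ref{th:tate} is Lemma~\ref{lem:Lambda}$(ii)$. Number the basis of $\Lambda$ so that $h_1,\dots,h_s$ is a basis of $\Qb\Lambda$ over $\Qb$. Let $h=\sum_{j\leq s}\beta_jh_j$ with $\beta_j\in K$. For almost all $v$, Lemmas~\ref{lem:DD} and~\ref{lem:Lambda}$(i)$ give
\[
h^\varphi-ph\equiv\sum_{j\leq s}\big(\sigma(\beta_j)-\beta_j\big)h_j^\varphi\mod p\cO[[t]].
\]
Choose $B$ such that $h_1,\dots,h_s$ are linearly independent modulo $t^B$. For almost all $v$, they remain so modulo $(p,t^B)$. If the right-hand side lies in $p\cO[[t]]$, we thus have $\sigma(\beta_j)\equiv\beta_j\bmod p$ for all $j$. For almost all $v$ this forces $\sigma(\beta_j)=\beta_j$, since distinct conjugates of $\beta_j$ remain distinct modulo $v$. The converse is clear. So, for almost all $v$, the series $\exp(h)$ is $v$-integral if and only if every $\beta_j$ lies in $\Q_p$.

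By Chebotarev's theorem, this happens for almost all $v$ only if every $\beta_j$ is rational. Apply this to $h=h_i$ with $i>s$. By Lemma~\ref{lem:Lambda}$(i)$, $h_i$ would be a $\Q$-linear combination of $h_1,\dots,h_s$. Hence $s=\rho$, and Theorem~\ref{th:tate} is proved.

\section{Proof of the corollaries}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:op}]
Let $V$ be the solution space of $L_F$, and let $\nu$ be its highest weight. Both $F$ and $\tau F$ have degree $\nu$. A fundamental weight is not the sum of two nonzero dominant weights. So $F$ is irreducible in $\widetilde{R}$, by \eqref{eq:deg}.

If $F$ divided $\tau F$, then $\tau$ would lie in $\cK$. The irreducible representations $V$ and $\tau V$ would meet, hence be equal, and $\tau$ would be constant by Schur's lemma. This is excluded since $h\neq0$. So $F$ and $\tau F$ are coprime in $\widetilde{R}$, and $F$ generates the ideal $\{y\in R:y\tau\in R\}$.
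\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:smooth}]
By Theorem~\ref{th:main}, it suffices to assume \CY{} and to show that \Tv{} fails for almost all $v$. Suppose that \Tv{} holds, and let $\delta$ be the residue degree of $v$. The vectors $a_0$ and $a_1$ are independent, because $h$ is not constant. So $\varphi_E^\delta$, for $E=E_F$, has two eigenvalues whose ratio is $p^\delta$. By Proposition~\ref{prop:ant}, the same is true of $\varphi^\delta$ on $\cH_0^{\otimes k}\otimes K_v$, for any $k$ such that $E$ occurs in $H^{\otimes k}$.

For almost all $v$, however, $\cH_0\otimes K_v$ is the $n$-th crystalline cohomology group of a smooth projective variety over the residue field. By \cite{De2,KM}, all the eigenvalues of $\varphi^\delta$ on its $k$-th tensor power are algebraic numbers of complex absolute value $p^{\delta nk/2}$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:several}]
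The field $\cP(e^{h_1},\dots,e^{h_k})$ is a Picard--Vessiot extension of $\cP$ with diagonalizable group. So each of its intermediate differential fields is generated by monomials in the $e^{\pm h_i}$. In particular
\[
\cP(\xi,\theta\xi,\theta^2\xi,\dots)=\cP(e^{g_1},\dots,e^{g_l}),
\]
where the $g_j$ are $\mathbb{Z}$-linear combinations of the $h_i$.

Suppose that $\xi$ is $v$-integral, with $v$ outside a suitable finite set. By Lemma~\ref{lem:S}$(iii)$, both $g_j$ and $e^{g_j}$ are rational functions of $\log t$ whose coefficients are meromorphic in the open $v$-adic unit disc. Being power series, they are themselves meromorphic there. The logarithmic differential of $e^{g_j}$ is $dg_j$, which has no residues. So $e^{g_j}$ has neither zeros nor poles in the disc. Its constant term is $1$, and it is therefore $v$-integral.
\end{proof}

\end{document}
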